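\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{claim}[thm]{Claim}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\bfG}{\mathbf{G}}
\newcommand{\bfH}{\mathbf{H}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Zar}{\mathrm{Zar}}
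\newcommand{\mot}{\mathrm{mot}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Fl}{\mathrm{Fl}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{length}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\renewcommand{\phi}{\varphi}

\title[Interpolation by Periods]{Interpolation by Periods and the Ax--Schanuel Theorem at Finite Order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Ax--Schanuel theorem of Bakker and Tsimerman bounds from below the dimension of the Zariski closure of a germ in a leaf of the period torsor of a variation of mixed Hodge structures. We strengthen it to an interpolation theorem. On any formal germ in the leaf, every jet of order $N$ is the jet of a polynomial of degree $O(N^\rho)$, where $\rho$ is read off from monodromy. For germs lying over algebraic subvarieties this exponent is exact at every point. We also prove a version for all finite subschemes of the leaf with one uniform constant.

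As consequences we obtain an optimal bound for the order of contact of a germ with an algebraic variety, and an optimal measure of algebraic independence in the geometric Andr\'e--Grothendieck period conjecture at any place of good reduction.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Measuring the transcendence of periods}

\subsubsection{Period conjectures}
The periods of a motive $M$ over a field $K\subset\C$ are the entries of a matrix comparing its de Rham and Betti realizations. Andr\'e's extension \cite{AndreLetter} of Grothendieck's conjecture predicts that these numbers and $K$ together have transcendence degree at least $\dim\bfG_\mot(M)$. Bakker and Tsimerman \cite{BT} proved the geometric form of this prediction, in which a complex function field $k$ plays the role of $\Q$ and a field $k^\an$ of meromorphic germs plays the role of $\C$. Ax's theorem on exponentials \cite{Ax} is a special case.

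\subsubsection{Measures of algebraic independence}
A point has transcendence degree at least $g$ if it lies on no variety of dimension less than $g$ over the ground field. A \emph{measure} of algebraic independence says how close the point can come to such a variety, in terms of the degree and height of the variety. For numbers, sharp measures are largely conjectural, and their statements usually need a Diophantine hypothesis on the point; see \cite[\S4]{Wal} and \cite{RW}.

For power series which solve a system of algebraic differential equations, sharp measures are due to Nesterenko \cite{Nes89,Nes96}. This covers Grothendieck's case of the geometric conjecture, where $K$ is algebraic over $k$. In Andr\'e's case $K$ is generated by arbitrary germs. These need not satisfy any differential equation, and they may be extremely well approximated by algebraic functions.

\subsubsection{The functional measure}\label{secfunctional}
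Let $k=\C(t)$, let $k^\an$ be the field of meromorphic germs at $0$, and let $k\subset K\subset k^\an$ with $K/k$ finitely generated. Let $M$ be a Nori motive over $K$ in the sense of \cite[\S4]{BT}. We assume that $M$ has \emph{good reduction} at $0$. By this we mean that $K\subset k^\an$ is induced by a holomorphic germ $\tau:(\C,0)\to S$, where $S$ is a smooth complex model of $K$ over which the Hodge realization of $M$ is an admissible variation.

Shrink $S$ so that it is affine and the de Rham bundle is trivial. Let $\theta=(\theta_1,\dots,\theta_m)$ list the coordinates of $\tau$ and the entries of the period matrix along $\tau$, so that $k(\theta)=K(\text{periods of }M)$. For an irreducible $k$-subvariety $Y\subset\bA^m_k$, let $\hgt Y$ be its height (the degree in $t$ of its Chow form) and put
\[\ord_\theta Y=\min\{\ord_{t=0}P(t,\theta)\mid P\in\C[t,X_1,\dots,X_m],\ P|_Y=0\}.\]
By \cite[Theorem 1.1]{BT} this is finite when $\dim Y$ is smaller than the dimension of the relative motivic Galois group $\bfG_\mot(M/\C)$. We bound it.

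\begin{thm}[see Theorem \ref{measure}]\label{measureintro}
Let $g=\dim\bfG_\mot(M/\C)$. There is a constant $C$ such that every irreducible $k$-subvariety $Y\subset \bA^m_k$ of dimension $y<g$ satisfies
\[\ord_\theta Y\leq C\,(\hgt Y+\deg Y)\,(\deg Y)^{\frac{y+1}{g-y}}.\]
\end{thm}

No Diophantine hypothesis on $\theta$ is needed. The dependence on both the height and the degree is best possible (Proposition \ref{sharp}).

\subsection{Ax--Schanuel at finite order}

\subsubsection{Motivation}
Let $S$ be a smooth connected quasiprojective variety and $\cV$ an admissible graded-polarizable variation of integral mixed Hodge structures on $S$. We use the following notation.
\begin{itemize}
\item $V_0$ is the rational fiber of $\cV$ at a base point, $\bfG\subset\GL(V_0)$ is the connected algebraic monodromy group, and $g=\dim\bfG$.
\item In the algebraic bundle of isomorphisms from the complex fibers of $\cV$ to $V_{0,\C}$, the parallel transport operators form a complex submanifold $\Sigma$. Its Zariski closure $\pi:\Omega\to S$ is the \emph{period torsor} of \cite{BT}. It is smooth of dimension $\dim S+g$, and it carries an algebraic foliation $\cF$ whose leaves are translates of $\Sigma$.
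\item $\phi:\Sigma\to\Fl$ is the period map, with values in a flag variety of $V_{0,\C}$.
\item A \emph{formal germ} at $p\in\Sigma$ is a closed subscheme $U\subset\Spec\widehat\cO_{\Sigma,p}$. Irreducible germs are taken to be reduced. We write $U_N\subset U$ for the finite scheme defined by the $N$th power of the maximal ideal.
\item For an irreducible germ $U$, formal or analytic, $g(U)$ is the dimension of the algebraic monodromy group of $\cV$ over the smooth locus of $\pi(U)^\Zar$.
\end{itemize}
The equality $g(U)=g$ says that $\pi(U)$ lies in no proper weak Mumford--Tate subvariety. The main theorem of \cite{BT}, applied over the smooth locus of $\pi(U)^\Zar$, reads as follows. It can also be derived from the theorem of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} on flat torsors.

\begin{thm}[Bakker--Tsimerman {\cite[Theorem 1.3]{BT}}]\label{AS}
Every irreducible analytic germ $U$ in a leaf of $\Omega$ satisfies $\dim U^\Zar\geq\dim U+g(U)$.
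\end{thm}

Fix a locally closed embedding $\Omega\subset\bP^n$ and let $u=\dim U$. Theorem \ref{AS} says that forms of degree $D$ restrict to $\gg D^{u+g(U)}$ independent functions on $U$. It does not say how many Taylor coefficients one must inspect to see this independence. The best one could hope for is that the first $\asymp D^{u+g(U)}$ coefficients can be prescribed at will. Subgerms with small monodromy can prevent this, and we show that nothing else does.

\subsubsection{Main results}
For a finite subscheme $A\subset\bP^n$, let $D(A)$ be the least $D\geq1$ for which $H^0(\bP^n,\cO(D))\to H^0(A,\cO(D))$ is surjective. For a positive-dimensional formal germ $U$ put
\[\rho(U)=\max_{U'\subset U}\ \frac{\dim U'}{\dim U'+g(U')},\]
where $U'$ runs over the irreducible positive-dimensional formal germs contained in $U$.

\begin{thm}\label{main}
Let $U$ be a positive-dimensional formal germ at any point $p\in\Sigma$. There is a constant $C$ such that
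\[D(U_N)\leq C\,N^{\rho(U)}\qquad\text{for all }N\geq1,\]
and such that every irreducible variety $W\subset\bP^n$ satisfies
\begin{equation}\label{lengthbound}
\len(U_N\cap W)\leq C\,\deg W\cdot N^{\rho(U)\dim W}.
\end{equation}
If $U$ is the germ of $\Sigma\cap\pi^{-1}(Y)$ for an algebraic subvariety $Y\subset S$, then also $D(U_N)\geq C^{-1}N^{\rho(U)}$.
\end{thm}

For an irreducible formal curve we have $\rho(U)=1/(1+g(U))$. If such a curve lies in $W$, letting $N\to\infty$ in \eqref{lengthbound} gives back $\dim W\geq1+g(U)$.

Next put $\ord_UW=\sup\{N\mid U_N\subset W\}$. Theorem \ref{AS} amounts to the finiteness of the left-hand side in the following estimate.

\begin{thm}\label{contact}
Let $U$ be an irreducible formal germ of dimension $u\geq1$ with $g(U)=g$. There is a constant $C$ such that every irreducible variety $W\subset\bP^n$ of dimension $u+c$, where $0\leq c<g$, satisfies
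\[\ord_UW\leq C\,(\deg W)^{\frac{g+1}{g-c}}.\]
If $\rho(U)=u/(u+g)$, the exponent may be replaced by $\frac{g+u}{u(g-c)}$.
\end{thm}

Both exponents are optimal; see Proposition \ref{sharp}.

The constants above depend on $U$. Our third result has no germ in it. It applies to all finite subschemes of $\Sigma$ at once, and its error terms come from the local forms of the weak Mumford--Tate subvarieties.

\begin{defn}\label{defws}
Let $p\in\Sigma$. Let $\bfH\subset\bfG$ be a connected $\Q$-subgroup whose radical is unipotent and which is normalized by the Mumford--Tate group of the mixed Hodge structure $\phi(p)$. The germ $Z$ at $p$ of the analytic subspace $\phi^{-1}(\bfH(\C)\phi(p))$ is called a \emph{weakly special germ}, of \emph{rank} $\dim\bfH$. It need not be reduced, and $\bfH$ is part of the data.
\end{defn}

For a finite subscheme $A\subset\Sigma$ put
\[\ell_h(A)=\sum_{p\in A}\ \max_Z\,\bigl(\len(A\cap Z)-1\bigr),\]
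where $Z$ runs over the weakly special germs at $p$ of rank at most $h$.

\begin{thm}\label{uniform}
There is a constant $C$, depending only on $\cV$ and the embedding of $\Omega$, such that every finite subscheme $A\subset\Sigma$ satisfies
\[D(A)\leq C\max\Bigl(D(A_\red),\ \max_{0\leq h\leq g}\ell_h(A)^{\frac1{h+1}}\Bigr).\]
\end{thm}

In particular, an atypical intersection of large length must be highly tangent to a proper weakly special germ (Corollary \ref{finiteAS}). This holds for isolated intersections too, about which Theorem \ref{AS} is silent.

\subsubsection{Related work}
Effective and uniform consequences of Ax--Schanuel have been obtained by Binyamini--Daw \cite{BD}, Pila--Scanlon \cite{PS} and, on the period torsor, Baldi--Urbanik \cite{BU}. They control the weakly special subvarieties which account for positive-dimensional atypical intersections. Gabrielov and Khovanskii \cite{GK} bound the multiplicity of an isolated intersection with a leaf of any algebraic foliation, with an exponent that depends on the ambient dimension rather than on monodromy. To our knowledge, none of the statements above was known for a germ whose projection to $S$ is an arbitrary transcendental one.

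The shape of Theorem \ref{main} is modeled on the interpolation lemmas for commutative groups of Masser \cite{Masser} and Fischler--Nakamaye \cite{FN}. The latter relate interpolation to Seshadri constants, and inequalities for curves also appear in recent work on logarithms; see \cite{LJZ} and its references. Cutting a variety by a derivative of its equations is Nesterenko's method. We use it in the form given by Binyamini \cite{Bin}, who works with Samuel multiplicities and a Rolle lemma along a trajectory of a vector field. The comparison of zero sets in several degrees comes from the theory of zero estimates \cite{Phil}.

The new ingredients are Proposition \ref{firstintegrals}, which attaches a weakly special germ to a branch of a variety, and Proposition \ref{jacobian}(b), a Rolle inequality comparing two orders of truncation. Theorem \ref{AS} is an input to the first of these, so we do not reprove it. All of our points lie over $S$: we prove nothing at boundary points, where $\cV$ degenerates.

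\subsection{Outline}
Section \ref{secbackground} contains what we need about multiplicities, positivity and weakly special germs. In \S\ref{secproof} we prove a general interpolation criterion and derive Theorems \ref{main}, \ref{contact} and \ref{uniform} from it. In \S\ref{secmeasure} we vary the polarization in the criterion to obtain Theorem \ref{measureintro}. In \S\ref{secapp} we treat isolated intersections, show that the exponents are optimal, and give two examples.

\section{Background Results}\label{secbackground}

\subsection{Conventions}\label{conventions}
In order to handle heights we allow a more general ambient space. Let $\bP$ be a product of projective spaces, of total dimension $n$, in which $\Omega$ is locally closed. Let $L$ be an ample line bundle on $\bP$. A \emph{form of degree $D$} is a section of $L^D$, and $D(A)$ is defined using these forms. From now on a \emph{variety} is an irreducible closed subvariety $W\subset\bP$. If $\dim W=w$ then $\deg W=(L^w\cdot W)$.

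Let $\chi_W(D)$ be the dimension of the space of restrictions to $W$ of forms of degree $D$. The classical bound for the span of a projective variety gives
\begin{equation}\label{span}
\chi_W(D)\leq D^w\deg W+w.
\end{equation}

Fix an integer $c_0\geq1$ with two properties. First, $\overline\Omega$ is cut out by sections of $\cO(c_0,\dots,c_0)$. Second, the annihilator of $\cF$ in $T^\vee_\bP|_\Omega$ is generated by the restrictions of finitely many global sections $\nu_i$ of $T_\bP^\vee(c_0,\dots,c_0)$. This integer does not depend on $L$.

Near $p\in\Sigma$ we choose a holomorphic submersion $z=(z_1,\dots,z_g)$ on $\Omega$ whose fibers are the local leaves, with $z(p)=0$. The ideal of $\Sigma$ in $\Omega$ at $p$ is then $\fa=(z_1,\dots,z_g)$.

\subsection{Multiplicities}
We refer to \cite[\S14]{Mat} and \cite{HS} for Samuel multiplicities and integral closure; the latter is denoted by a bar. A \emph{branch} of $W$ at $p$ is an irreducible component of the analytic germ $(W,p)$. There are at most $\mult_pW\leq\deg W$ of them.

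Let $A\subset\bP$ be a finite subscheme with ideal $J$. Put $e(J;W)=\sum_{p\in A\cap W}e(J\cO_{W,p})$, and extend this linearly to cycles. A point contributes $1$ if it lies in $A$. The number $e(J;W)$ is the sum of the multiplicities $e(J;B)$ over the local rings $B$ of the branches of $W$ at points of $A$. If a form $f$ does not vanish identically on $W$, it cuts out a cycle $W\cdot f$, and $e(J;W\cdot f)=\sum_Be(J;B/fB)$.

If $Q\subset B$ is primary to the maximal ideal and $0\neq f\in Q$, then $e(Q;B)\leq e(Q;B/fB)$ by \cite[Theorem 14.9]{Mat}. Multiplicities do not change under integral closure, so
\begin{equation}\label{cut}
e(J;W)\leq e(J;W\cdot f)\qquad\text{if }f\in\overline{J\cO_{W,p}}\text{ for all }p\in A\cap W.
\end{equation}

\begin{thm}[Ma--Quy--Smirnov {\cite[Theorem 6]{MQS}}]\label{MQS}
Let $B$ be a formally equidimensional Noetherian local ring and $Q$ an ideal primary to the maximal ideal. Then $\len(B/\overline Q)\leq e(Q;B)$.
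\end{thm}

This applies to the local ring of a branch.

\begin{lemma}\label{colon}
Let $B$ be the local ring of a positive-dimensional branch at a point of $A$, and let $0\neq\Delta\in B$. Suppose that an ideal $I\subset B$ is generated by $r$ elements and that $\Delta I\subset\overline{JB}$. Then
\[\len\bigl(B/\overline{JB}\bigr)\leq\len\bigl(B/(JB+I)\bigr)+r\,e(J;B/\Delta B).\]
\end{lemma}
\begin{proof}
The ideal $Q=(\overline{JB}:I)$ is integrally closed and contains $J$ and $\Delta$. The module $(\overline{JB}+I)/\overline{JB}$ is a quotient of $(B/Q)^r$. If $Q\neq B$, then Theorem \ref{MQS} gives
\[\len(B/Q)\leq e(Q;B)\leq e(Q;B/\Delta B)\leq e(J;B/\Delta B).\qedhere\]
\end{proof}

\begin{lemma}\label{CH}
Let $U$ be a positive-dimensional formal germ at $p$ and $J$ the ideal of $U_N$. If a variety $W$ contains $U_N$, then $N\leq e(J;W)$.
\end{lemma}
\begin{proof}
Put $e=e(J;W)$ and let $(y_1,\dots,y_w)$ be a minimal reduction of $J$ in $\cO^\an_{W,p}$. This ring is finite and torsion-free of rank $e$ over $\C\{y\}$. The characteristic polynomial of any $x$ in its maximal ideal is a Weierstrass polynomial of degree $e$, so $x^e\in(y)$. Hence $x^e$ vanishes on $U_N$. As $\dim U>0$, we can choose for $x$ a coordinate whose class in degree one of $\gr\cO_U$ is not nilpotent. Then $x^e$ has order exactly $e$ on $U$, so $e\geq N$.
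\end{proof}

\subsection{Positivity}
For a nonempty finite subscheme $A\subset\bP$ with ideal $J$, put
\[s(A)=\sup_{\dim W\geq1}\left(\frac{e(J;W)}{\deg W}\right)^{1/\dim W}.\]
This is the $s$-invariant of Cutkosky--Ein--Lazarsfeld \cite{CEL}, the reciprocal of a Seshadri constant. Every effective cycle $X$ of dimension $r\geq0$ satisfies $e(J;X)\leq s(A)^r\deg X$.

We use multiplier ideals $\cJ(\cdot)$ as in \cite[Chapter 9]{Laz}. Skoda's theorem gives $\cJ(I^n)\subset I$ for every nonzero ideal sheaf $I$ on $\bP$, and these two ideals have the same zero set.

\begin{lemma}\label{seshadri}
\begin{enumerate}[label=(\alph*)]
\item If $J\otimes L^D$ is globally generated, then $s(A)\leq D$. This is the case for $D>D(A)$, and for $D=1$ if $A$ is a reduced point.
\item $D(A)\leq\lceil n\,s(A)\rceil$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\beta:\bP'\to\bP$ be a log resolution of $J$ which is an isomorphism away from $A$, and write $J\cO_{\bP'}=\cO(-F)$. The strict transform $W'$ of a variety $W$ of dimension $w\geq1$ satisfies
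\[\bigl((D\beta^*L-F)^w\cdot W'\bigr)=D^w\deg W-e(J;W).\]
If $J\otimes L^D$ is globally generated, this is nonnegative. In the embedding given by $L$ the ideal of $A$ is $(D(A)+1)$-regular. This proves (a).

The same formula for curves shows that $s(A)\beta^*L-F$ is nef, since $-F$ is nonnegative on contracted curves. As $-K_\bP$ is ample, $\beta^*(DL-K_\bP)-nF$ is nef and big for $D\geq ns(A)$. The Kawamata--Viehweg theorem now gives $H^1(\bP,L^D\otimes\cJ(J^n))=0$. So forms of degree $D$ take all values on the finite scheme defined by $\cJ(J^n)$, and this scheme contains $A$.
\end{proof}

We say that a variety is \emph{defined in degree $d$} if it is an irreducible component of the common zero set of a collection of forms of degree $d\geq1$. Estimates of the next kind are due to Chardin and Philippon \cite{CP}. We include a proof because we need them uniformly in $L$.

\begin{lemma}\label{hilbert}
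Let $W$ be a variety of dimension $w\geq1$ defined in degree $d$.
\begin{enumerate}[label=(\alph*)]
\item The forms of degree $2nd$ vanishing on $W$ generate its ideal at its generic point.
\item $\chi_W(nD)\geq D^w\deg W$ for every integer $D\geq d$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $I\neq0$ is an ideal sheaf with $I\otimes L^d$ globally generated, Nadel's vanishing theorem gives
\begin{equation}\label{nadel}
H^i(\bP,L^D\otimes\cJ(I^c))=0\qquad\text{for }i>0\text{ and }D\geq cd.
\end{equation}
Let $I$ be generated by the forms defining $W$.

For (a) we may assume $W\neq\bP$. Let $c\leq n$ be the log canonical threshold of $I$ at the generic point of $W$. There $\cJ(I^c)$ is a proper radical ideal with no zeros outside $W$, so it is the maximal ideal. By \eqref{nadel} and Castelnuovo--Mumford regularity, $\cJ(I^c)\otimes L^{2nd}$ is globally generated.

For (b), let $I'$ be generated by $I$ and $w$ general forms of degree $D$. Its zero set has $D^w\deg W$ distinct isolated points on $W$. By \eqref{nadel} applied to $\cJ(I'^n)$, forms of degree $nD$ take arbitrary values at these points.
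\end{proof}

\subsection{Weakly special germs}
We use three facts from Hodge theory, for which see \cite{Andre} and \cite{SZ}.
\begin{itemize}
\item A rational subspace of a tensor construction on a mixed Hodge structure is a substructure if and only if the Mumford--Tate group preserves it.
\item The connected algebraic monodromy group of an admissible variation has a unipotent radical equal to its radical.
\item The monodromy invariants of an admissible variation form a constant subvariation (the theorem of the fixed part).
\end{itemize}

\begin{lemma}\label{chevalley}
There is a tensor construction $T$ on $V_0$ such that every connected subgroup $\bfH\subset\GL(V_0)$ whose radical is unipotent is the pointwise stabilizer of $T^\bfH$.
\end{lemma}
\begin{proof}
Over $\C$ such a group is generated by unipotent one-parameter subgroups, so it is the closure of a product of at most $\dim\bfH$ of them. It is therefore a closed subvariety of $\End(V_0)$ of bounded degree. Hence it is the zero set of the space $I_\bfH$ of polynomials of degree at most $d_0$ vanishing on it, where $d_0$ depends only on $\dim V_0$.

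Let $\GL(V_0)$ act by translation on $T=\bigwedge^\bullet\Q[\End(V_0)]_{\leq d_0}$. Then $\bfH$ is the stabilizer of the line $\det I_\bfH\subset T$. It fixes this line pointwise because it has no nontrivial characters.
\end{proof}

Fix such a $T$. A flag $y\in\Fl$ induces a filtration $F_y^\bullet$ of $T_\C$. By the lemma, the Mumford--Tate group of $\phi(p)$ normalizes $\bfH$ if and only if $T^\bfH$ is a substructure of $T$ at $\phi(p)$.

\begin{lemma}\label{equations}
Let $Z$ be a weakly special germ at $p$ with group $\bfH$. Put $x=\phi(p)$ and $E=T^\bfH$. Then $Z$ is the analytic subspace defined by the conditions
\begin{equation}\label{linear}
F^i_x\cap E_\C\subset F^i_{\phi(q)}\qquad\text{for all }i.
\end{equation}
Its ideal in $\Sigma$ is generated by at most $\dim\Fl$ elements.
\end{lemma}
\begin{proof}
Let $X\subset\Fl$ be the closed subscheme of flags $y$ with $F^i_x\cap E_\C\subset F^i_y$ for all $i$. It contains the smooth orbit $\bfH(\C)x$. The infinitesimal action $\End(V_0)\to\Hom(E,T)$ is a morphism of mixed Hodge structures at $x$, with kernel $\operatorname{Lie}\bfH$. The tangent space $T_xX\subset\End(V_{0,\C})/F^0$ is the image of the preimage of $F^0\Hom(E,T)$. By strictness this preimage is $\operatorname{Lie}\bfH_\C+F^0$. So $X$ and the orbit have the same tangent space at $x$, and hence the same germ. Both assertions follow.
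\end{proof}

\begin{lemma}\label{smallmonodromy}
If an irreducible formal germ $U$ lies in a weakly special germ $Z$ of rank $h$, then $g(U)\leq h$.
\end{lemma}
\begin{proof}
Give $E$ the constant mixed Hodge structure it has at $x$, and consider the admissible variation with fiber $\Hom(E,T)$. A multiple $\iota$ of the inclusion $E\to T$ is a flat integral local section. By Lemma \ref{equations} it is a Hodge class along $\pi(Z)$. Thus $U$ lifts to an irreducible component of the locus of Hodge classes.

By Brosnan--Pearlstein--Schnell \cite[Theorem 1 and Corollary 2]{BPS}, each such component is algebraic and finite over $S$. The Zariski closure of the lift is then finite over $\pi(U)^\Zar$, and its monodromy fixes $\iota$. The stabilizer of $\iota$ is $\bfH$.
\end{proof}

Although there may be infinitely many weakly special germs at $p$, they form a bounded family. This is why no Diophantine hypothesis appears in our theorems.

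\begin{lemma}\label{bounded}
Let $U$ be a formal germ at $p$. There is $b\geq1$ such that
\[\len(U_N\cap\Lambda\cap Z)\leq b\,N^{\dim(U\cap\Lambda\cap Z)}\]
for all $N\geq1$, all weakly special germs $Z$ at $p$, and all linear subspaces $\Lambda\ni p$ of a fixed affine chart, including the chart itself.
\end{lemma}
\begin{proof}
The conditions \eqref{linear} are linear in the vectors of $F_x^i\cap E_\C$. So there is one finite-dimensional subspace $Q$ of the maximal ideal $\fm\subset\cO_U$ such that the ideal of each $U\cap\Lambda\cap Z$ is generated by a subspace of $Q$. Such ideals are parametrized by the affine space of $(\dim Q)$-tuples in $Q$.

Let $\Spec R$ be an integral closed subscheme of this affine space, and let $P$ be the quotient of $\cO_U\otimes_\C R$ by the universal tuple. The ring $\gr_\fm P$ is a finitely generated $R$-algebra. By generic freeness, all the modules $P/\fm^NP$ are flat over a single dense open subset of $\Spec R$. On that subset the Hilbert--Samuel function of the fibers is constant. By Noetherian induction only finitely many Hilbert--Samuel functions occur, and each has the stated growth.
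\end{proof}

Let $W\subset\overline\Omega$ be a variety meeting $\Omega$. Its \emph{horizontal dimension} is the dimension of $T_qW\cap\cF_q$ at a general point $q$. A function $f$ on a branch of $W$ is a \emph{first integral} if $df$ annihilates $T_qW\cap\cF_q$ at general points of the branch. Since $\pi$ identifies $(\Sigma,p)$ with $(S,\pi(p))$, the ideal of a weakly special germ $Z$ at $p$ pulls back along $\pi$ to an ideal $I_ZB$ in the local ring $B$ of any branch at $p$.

\begin{prop}\label{firstintegrals}
Let $W$ have dimension $w$ and horizontal dimension $j\geq1$. Let $W_\alpha$ be a branch of $W$ at $p\in\Sigma$, with local ring $B$. Then there is a weakly special germ $Z$ at $p$, of rank at most $w-j$, such that $I_ZB$ is contained in an ideal generated by first integrals vanishing at $p$.
\end{prop}
\begin{proof}
Represent $W_\alpha$ by an irreducible analytic set lying over a small ball around $\pi(p)$. The sheet of $\Sigma$ through $p$ trivializes the local system on this ball. Each $q\in W_\alpha$ therefore determines a mixed Hodge structure on $T$, namely the one at $\pi(q)$, and we write $F_q^\bullet$ for its Hodge filtration. Let $W^\circ\subset W_\alpha$ be the connected dense open set on which $W$ is smooth and $TW\cap\cF$ has rank $j$.

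The map $z$ has constant rank on $W^\circ$. So each $q\in W^\circ$ lies on a small connected $j$-dimensional manifold $U_q\subset W^\circ$ which is contained in a leaf and has tangent bundle $TW\cap\cF$. Let $\bfH_q\subset\bfG$ be the connected algebraic monodromy group of the smooth locus of $\pi(U_q)^\Zar$, based at a point of $\pi(U_q)$. Its radical is unipotent, and Theorem \ref{AS} gives $\dim\bfH_q\leq w-j$.

Apply the theorem of the fixed part on a finite cover of that smooth locus. It shows that $T^{\bfH_q}$ is a substructure of $T$ with constant Hodge filtration on a nonempty open subset of $U_q$. For the inclusion of a fixed mixed Hodge structure into $T$, being a morphism is a closed analytic condition. So the same holds on all of $U_q$.

There are countably many $\Q$-subgroups of $\bfG$. By Baire's theorem there is one, $\bfH$, for which $\Theta=\{q\mid\bfH_q=\bfH\}$ is dense in a nonempty open subset of $W^\circ$. Put $E=T^\bfH$. The space $E$ is a substructure at $q$ if and only if the line $\det E$ is. In that case the line has type $(a,a)$, where $a$ is determined by the weight filtration and so is independent of $q$. The condition is therefore $\det E\subset F_q^a$, which is closed and analytic. It holds on $\Theta$, hence on $W_\alpha$, hence at $p$. Thus $\bfH$ defines a weakly special germ $Z$ at $p$.

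The dimensions of the spaces $F^i_q\cap E_\C$ are upper semicontinuous in $q$, and their sum over a large fixed range of $i$ is determined by $a$. So they are constant, and $q\mapsto F_q^\bullet\cap E_\C$ is a holomorphic map $\Psi$ from $W_\alpha$ to a flag variety of $E_\C$. Its differential annihilates $TW\cap\cF$ at the points of $\Theta$, and therefore on $W^\circ$. Hence local coordinates centered at $\Psi(p)$ pull back to first integrals vanishing at $p$. Modulo these functions the conditions \eqref{linear} hold, and we conclude by Lemma \ref{equations}.
\end{proof}

\section{Proofs of Theorems \ref{main}, \ref{contact} and \ref{uniform}}\label{secproof}

Let $A\subset\Sigma$ be a nonempty finite subscheme with ideal $J\subset\cO_\bP$, and let $\fm$ be the ideal of $A_\red$. Let $A_N$ be the subscheme with ideal $J_N=J+\fm^N$. Thus $A_1=A_\red$, and $A_N=A$ for large $N$.

\subsection{The Jacobian}
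Put $c_1=n(n+1)(2n+c_0)$.

\begin{prop}\label{jacobian}
Let $W\subset\overline\Omega$ be a variety meeting $A$, of dimension $w\geq1$ and horizontal dimension $j$, defined in degree $d$. There is a form $\Delta$ of degree $c_1d$, not identically zero on $W$, with the following properties.
\begin{enumerate}[label=(\alph*)]
\item Let $B$ be the local ring of a branch of $W$ at $p\in A$, and let $f\in B$ be a first integral with $f(p)=0$. Then $\Delta f\in\overline{JB}$.
\item Suppose that $0<j<w$ and that $N=\lambda M$ for integers $\lambda\geq1$ and $M\geq2$. Then
\[e(J_N;W)\leq\lambda^j\bigl(e(J_M;W)+2\,e(J_N;W\cdot\Delta)\bigr).\]
\end{enumerate}
\end{prop}
\begin{proof}
\emph{Construction of $\Delta$.} Choose a product of affine charts containing $A$, with coordinates $x_1,\dots,x_n$, and regard forms as polynomials. Consider the matrix whose rows are the coefficients of the $\nu_i$ from \S\ref{conventions} and of the differentials of the forms of degree $2nd$ vanishing on $W$. Its entries are forms of degree $2nd+c_0$. By Lemma \ref{hilbert}(a), its kernel at a general $q\in W$ is $T_qW\cap\cF_q$.

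After renumbering, some minor $\Delta_0$ of size $n-j$ in the last $n-j$ columns is nonzero on $W$. Then $dx_1,\dots,dx_j$ restrict to a basis of the dual of $T_qW\cap\cF_q$ for general $q$. Put $\Delta=\Delta_0^{n+1}$, viewed as a form of degree $c_1d$.

Let $B$ be the local ring of a branch at $p\in A$. On $\Omega$ the $\nu_i$ are holomorphic combinations of the $dz_l$. So by Cramer's rule each $f\in B$ satisfies an identity
\begin{equation}\label{cramer}
\Delta_0\,df=\sum_{i=1}^ja_i\,dx_i+\sum_{l=1}^gb_l\,dz_l,\qquad a_i,b_l\in B,
\end{equation}
on the smooth locus of the branch. If $f$ is a first integral, then all $a_i$ are zero.

\emph{Two estimates along a divisor.} Let $E$ be a prime divisor over $p$ on a resolution of $W$ on which $\fm$ is invertible. It lies over one branch. Let $v=v_E$ be the order of vanishing along $E$. We measure the order of a differential form along $E$ by viewing it as a form with logarithmic poles. Then $df$ has order $v(f)$ whenever $f(p)=0$. So \eqref{cramer} gives
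\begin{equation}\label{val1}
v(\Delta f)\geq v(\fa)\qquad\text{for every first integral $f$ with }f(p)=0.
\end{equation}
We have $\fa B\subset JB$, and membership in $\overline{JB}$ is tested by such divisors. This proves (a).

The divisor $E$ maps to the exceptional divisor $\bP(T_p\bP)$ of the blowup of $p$. We claim that
\begin{equation}\label{val2}
v(\Delta)\geq v(\fa)-v(\fm)\qquad\text{if the image of $E$ in $\bP(T_p\bP)$ has dimension at least $j$.}
\end{equation}
Indeed, we can then choose linear functions $y_0,\dots,y_j$ vanishing at $p$ such that $v(y_i)=v(\fm)$ and the ratios $y_1/y_0,\dots,y_j/y_0$ are algebraically independent on $E$. The form
\[\omega=dy_0\wedge\dots\wedge dy_j=y_0^{j+1}\,\frac{dy_0}{y_0}\wedge d\Bigl(\frac{y_1}{y_0}\Bigr)\wedge\dots\wedge d\Bigl(\frac{y_j}{y_0}\Bigr)\]
has order exactly $(j+1)v(\fm)$, because $\omega/y_0^{j+1}$ has nonzero residue. By \eqref{cramer}, $\Delta\omega$ is a $B$-linear combination of products of $j+1$ of the forms $dx_1,\dots,dx_j,dz_1,\dots,dz_g$. Each nonzero product contains some $dz_l$, so it has order at least $v(\fa)+jv(\fm)$. This proves \eqref{val2}.

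\emph{Proof of (b).} On the blowup of $\bP$ along $J_NJ_M\fm$, write the pullbacks of $J_N$ and $J_M$ as $\cO(P_N)$ and $\cO(P_M)$. The divisors $P_N\leq P_M\leq0$ are supported over $A$ and are nef on the fibers. For a variety $X$ of dimension $r\geq1$ with strict transform $X'$, consider the mixed multiplicities
\[e_i(X)=-(P_N^{r-i}\cdot P_M^i\cdot X'),\qquad0\leq i\leq r,\]
and extend them linearly to cycles. We have $e_0(X)=e(J_N;X)$ and $e_r(X)=e(J_M;X)$.

Let $E$ run over the prime divisors above $A$ on a resolution of $X'$. For $i<r$ put $d_i(E)=(P_N^{r-1-i}\cdot P_M^i\cdot E)\geq0$. Then
\[e_i(X)=\sum_Ed_i(E)\,v_E(J_N),\qquad e_{i+1}(X)=\sum_Ed_i(E)\,v_E(J_M).\]
Since $J_M^\lambda\subset J_N\subset J_M$, it follows that
\begin{equation}\label{mixed}
e_{i+1}(X)\leq e_i(X)\leq\lambda\,e_{i+1}(X).
\end{equation}
Take $X=W$. Then $e(J_N;W)\leq\lambda^j\sum_Ed_j(E)v_E(J_N)$. We split this sum into two parts.

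Suppose that $v_E(J_N)=v_E(J_M)$. Then $P_M-P_N$ restricts to an effective divisor on $E$, so $d_i(E)$ is nondecreasing in $i$. Such divisors contribute at most $\sum_Ed_{w-1}(E)v_E(J_M)=e(J_M;W)$.

Suppose instead that $v_E(J_N)>v_E(J_M)$, with $E$ over $p$. At every point of $E$, the pullback of $J_M=J_N+\fm^M$ is a principal ideal which is a sum of two principal ideals, so it equals one of them. By assumption it is not the first. Hence $v_E(J_M)=Mv_E(\fm)$, and $P_M|_E$ is pulled back from $\bP(T_p\bP)$. If $d_j(E)>0$, the image of $E$ there must have dimension at least $j$. In that case \eqref{val2} gives
\[v_E(\Delta)\geq v_E(J_N)-v_E(\fm)\geq\tfrac12v_E(J_N),\]
because $v_E(J_N)>Mv_E(\fm)$ and $M\geq2$. So these divisors contribute at most $2\sum_Ed_j(E)v_E(\Delta)$.

Finally, the divisor of $\Delta$ on the resolution has intersection number zero with $P_N^{w-1-j}\cdot P_M^j$, since $L$ is trivial near $A$. This divisor is the sum of $\sum_Ev_E(\Delta)E$ and of a divisor which pushes forward to the strict transform of $W\cdot\Delta$. Therefore, using \eqref{mixed},
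\[\sum_Ed_j(E)\,v_E(\Delta)=e_j(W\cdot\Delta)\leq e(J_N;W\cdot\Delta).\qedhere\]
\end{proof}

\subsection{An interpolation criterion}

\begin{thm}\label{criterion}
Let $0\leq\rho<1$. There is a constant $C$, depending only on $\rho$, $n$, $c_0$ and the rank of $\cV$, with the following property. Let $A\subset\Sigma$ be a finite subscheme and let $\kappa\geq\max(1,s(A_\red))$. Suppose that
\begin{equation}\label{hyp}
\sum_\alpha\len(A_N\cap W_\alpha\cap Z_\alpha)\leq(\kappa N^\rho)^w\deg W
\end{equation}
whenever $N\geq1$, $W\subset\overline\Omega$ is a variety of dimension $w\geq1$, the $W_\alpha$ are its branches at the points of $A$, and each $Z_\alpha$ is a weakly special germ at the same point as $W_\alpha$, of rank at most $\min(w-1,(1-\rho)w)$. Then
\[s(A_N)\leq C\kappa N^\rho\qquad\text{for all }N\geq1.\]
\end{thm}

Note that $C$ does not depend on $L$. When $\rho=0$ it is enough to check \eqref{hyp} for $A$ itself.

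\begin{proof}
The sequence $s(A_N)$ is nondecreasing and eventually constant. So it suffices to treat powers of $2$, and among these we may choose $N$ maximizing $s(A_N)/N^\rho$. Put $s=s(A_N)$ and $R=s/(\kappa N^\rho)$. We derive a contradiction if $R$ exceeds a constant of the allowed kind. Note that $s\geq R$. Also $s\leq Ns(A_1)\leq N\kappa$ because $\fm^N\subset J_N$, and so $N\geq R$.

For a variety $W$ put
\[\overline\ell(W)=\sum_B\len\bigl(B/\overline{J_NB}\bigr),\]
the sum running over the local rings of its branches at points of $A$.

\begin{claim}\label{claim}
For every $\eta>0$ there are constants $\epsilon(\eta)>0$ and $R(\eta)\geq1$ with the following property. If $R\geq R(\eta)$, then every variety $W\subset\overline\Omega$ of dimension $w\geq1$ which is defined in degree $d\leq\epsilon(\eta)s$ satisfies $\overline\ell(W)\leq\eta\,s^w\deg W$.
\end{claim}

To prove the claim we may assume that $W$ meets $A$. Write $\epsilon=\epsilon(\eta)$, let $j$ be the horizontal dimension of $W$, and take $\Delta$ from Proposition \ref{jacobian}. By the definition of $s$,
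\begin{equation}\label{small}
e(J_N;W\cdot\Delta)\leq s^{w-1}c_1d\deg W\leq c_1\epsilon\,s^w\deg W.
\end{equation}
Put $c_2=\max(n,\dim\Fl)$. There are three cases.

\emph{Case 1: $j=0$.} Every function is a first integral. By Proposition \ref{jacobian}(a), Lemma \ref{colon} applies to $J_N$ on each branch, with $I$ the maximal ideal. The number of branches is at most $e(\fm;W)\leq\kappa^w\deg W$. With \eqref{small} this gives
\begin{equation}\label{case12}
\overline\ell(W)\leq(R^{-1}+c_1c_2\epsilon)\,s^w\deg W.
\end{equation}

\emph{Case 2: $j\geq\max(1,\rho w)$.} For each branch $W_\alpha$, with local ring $B$, let $Z_\alpha$ be given by Proposition \ref{firstintegrals}. Its rank is at most $w-j\leq\min(w-1,(1-\rho)w)$. By Proposition \ref{jacobian}(a) and Lemma \ref{equations}, Lemma \ref{colon} applies with $I=I_{Z_\alpha}B$ and $r=c_2$. Since $A\subset\Sigma$, the quotient $B/(J_NB+I)$ is the ring of $A_N\cap W_\alpha\cap Z_\alpha$. So \eqref{hyp} and \eqref{small} give \eqref{case12} again.

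\emph{Case 3: $0<j<\rho w$.} There are finitely many such pairs $(j,w)$. Fix a power of two $\lambda$ with $\lambda^{j-\rho w}\leq\eta/2$ for all of them. If $R\geq2\lambda$, then $M=N/\lambda$ is a power of two and $M\geq2$. The choice of $N$ gives $s(A_M)\leq\lambda^{-\rho}s$. By Theorem \ref{MQS}, Proposition \ref{jacobian}(b) and \eqref{small},
\[\overline\ell(W)\leq e(J_N;W)\leq\bigl(\lambda^{j-\rho w}+2\lambda^nc_1\epsilon\bigr)\,s^w\deg W.\]

In each case the claim follows on taking $\epsilon$ small and $R(\eta)$ large.

\medskip
Now let $X\subset\bP$ be any variety of dimension $r\geq1$. We construct a form $f$ of degree at most $s/2$, not identically zero on $X$, which lies in $\overline{J_N\cO_{X,p}}$ for every $p\in A\cap X$. Granting this, \eqref{cut} gives
\[e(J_N;X)\leq e(J_N;X\cdot f)\leq\tfrac12s^r\deg X.\]
Taking the supremum over $X$ yields $s\leq2^{-1/n}s$, the desired contradiction.

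If $X\not\subset\overline\Omega$, take for $f$ a form of degree $c_0$ which vanishes on $\overline\Omega$ but not on $X$. So assume $X\subset\overline\Omega$. Define constants
\[\epsilon_0=\frac1{2n},\qquad\eta_i=\frac12\Bigl(\frac{\epsilon_i}2\Bigr)^n,\qquad\epsilon_{i+1}=\frac1n\min\bigl(\epsilon_i,\epsilon(\eta_i)\bigr),\]
and put $D_i=\lfloor\epsilon_is\rfloor$ for $0\leq i\leq n$. We take $R$ so large that $R\geq R(\eta_i)$ and $D_i\geq c_0$ for all these $i$.

Let $X_i$ be the common zero set of the forms of degree $nD_i$ vanishing on $X$. Then $X\subset X_0\subset\dots\subset X_n\subset\overline\Omega$. Choose irreducible components $W_i$ of $X_i$ with $X\subset W_0\subset\dots\subset W_n$. Their dimensions lie between $1$ and $n$, so $W_i=W_{i+1}$ for some $i$. Call this variety $W$ and its dimension $w$.

The variety $W$ is defined in degree $nD_{i+1}$, which is at most $D_i$ and at most $\epsilon(\eta_i)s$. By Lemma \ref{hilbert}(b) and Claim \ref{claim},
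\[\chi_W(nD_i)\geq D_i^w\deg W\geq2\eta_i\,s^w\deg W>\overline\ell(W).\]
Hence there is a form $f$ of degree $nD_i\leq s/2$, not identically zero on $W$, which lies in $\overline{J_NB}$ for every branch of $W$ at a point of $A$. It is then integral over $J_N$ in the local rings of $W$ at these points, and so also in those of $X$. If $f$ vanished on $X$, it would vanish on $X_i\supset W$. So $f$ is as required.
\end{proof}

\subsection{Conclusion of the proofs}
In this subsection $\bP=\bP^n$ and $L=\cO(1)$. The value of $C$ may change from line to line.

\begin{proof}[Proof of Theorem \ref{main}]
Put $\rho=\rho(U)$. If $\rho=1$, the upper bound follows from $D(U_N)\leq N$. So assume $\rho<1$.

Let $Z$ be a weakly special germ at $p$ of rank $h\leq(1-\rho)w$, and put $u_Z=\dim(U\cap Z)$. If $u_Z>0$, apply Lemma \ref{smallmonodromy} to a component of $U\cap Z$ of dimension $u_Z$. We get $u_Z\leq\rho(u_Z+h)$, and hence $u_Z\leq\rho w$. By Lemma \ref{bounded}, $\len(U_N\cap Z)\leq bN^{\rho w}$ for all $N$. A variety $W$ has at most $\deg W$ branches at $p$. So every truncation $A$ of $U$ satisfies \eqref{hyp} with $\kappa=b$. Theorem \ref{criterion} and Lemma \ref{seshadri}(b) give $D(U_N)\leq CN^\rho$.

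Forms of degree $D(U_N)$ also take all values on $U_N\cap W$. Thus $\len(U_N\cap W)\leq\chi_W(D(U_N))$, and \eqref{span} gives \eqref{lengthbound}.

Now let $U$ be the germ of $\Sigma\cap\pi^{-1}(Y)$. Let $U'$ attain the maximum defining $\rho$, and put $Y'=\pi(U')^\Zar\subset Y$. Replace $U'$ by a branch of $\Sigma\cap\pi^{-1}(Y')$ containing it. This does not change $g(U')$ and does not decrease $u'=\dim U'$, so the maximum is still attained. An open part of this branch lies in a translate of the period torsor of the smooth locus of $Y'$. Hence its Zariski closure has dimension at most $u'+g(U')$. By \eqref{span},
\[N^{u'}/u'!\leq\len U'_N\leq C\,D(U_N)^{u'+g(U')},\]
which is the lower bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{contact}]
Suppose that $U_N\subset W$ with $N\geq1$. By Lemma \ref{smallmonodromy}, each of the countably many weakly special germs $Z$ at $p$ of rank less than $g$ satisfies $\dim(U\cap Z)\leq u-1$. Let $\Lambda$ be the intersection of $u-1$ very general hyperplanes through $p$. Then $U\cap\Lambda$ has dimension one, each of these $U\cap\Lambda\cap Z$ has dimension zero, and $W\cdot\Lambda$ is a cycle of dimension $c+1$.

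Let $A=U_N\cap\Lambda$, with ideal $J$. By Lemma \ref{bounded}, $\len(A\cap Z)\leq b$ if $Z$ has rank less than $g$, and $\len(A\cap Z)\leq bN$ for every $Z$. Here $b$ depends only on $U$. Germs of rank $g$ occur in \eqref{hyp} only for varieties of dimension at least $g+1$. So \eqref{hyp} holds with $\rho=0$ and $\kappa=bN^{1/(g+1)}$, and $s(A)\leq CN^{1/(g+1)}$.

The equations of $\Lambda$ lie in $J$. By Lemma \ref{CH} and \eqref{cut},
\[N\leq e(J;W)\leq e(J;W\cdot\Lambda)\leq C\,N^{\frac{c+1}{g+1}}\deg W.\]
This is the first assertion. If $\rho(U)=u/(u+g)$, then \eqref{lengthbound} gives $N^u\leq CN^{u(u+c)/(u+g)}\deg W$, which is the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{uniform}]
Let $D_0\geq1$ be the maximum on the right-hand side. Then $s(A_\red)\leq2D_0$ by Lemma \ref{seshadri}(a). A variety $W$ of dimension $w$ has at most $e(\fm;W)\leq(2D_0)^w\deg W$ branches at the points of $A$ in total, and at most $\deg W$ at any one point. With $h=\min(w-1,g)$, the left-hand side of \eqref{hyp} is therefore at most
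\[(2D_0)^w\deg W+\ell_h(A)\deg W\leq(3D_0)^w\deg W.\]
Apply Theorem \ref{criterion} with $\rho=0$ and $\kappa=3D_0$, and then Lemma \ref{seshadri}(b).
\end{proof}

\section{A measure in the geometric Andr\'e--Grothendieck period conjecture}\label{secmeasure}

\subsection{Heights}
Embed $\Omega$ in $\bP^m$, and let $H_1,H_2$ be the hyperplane classes of the two factors of $\bP=\bP^1\times\bP^m$. Let $k=\C(t)$. An irreducible subvariety $Y\subset\bP^m_k$ of dimension $y$ has a closure $\mathcal Y\subset\bP$ of dimension $y+1$, and
\[\deg Y=(H_1\cdot H_2^y\cdot\mathcal Y),\qquad\hgt Y=(H_2^{y+1}\cdot\mathcal Y).\]
Let $\theta(t)$ be a formal arc in $\Sigma$. Its graph $U$ is a smooth formal curve in the leaf $\C\times\Sigma$ of $\bA^1\times\Omega\subset\bP$, which is the period torsor of the pullback of $\cV$ to $\bA^1\times S$. We put $\ord_\theta Y=\ord_U\mathcal Y$. This agrees with the definition in \S\ref{secfunctional}.

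\subsection{The measure}

\begin{thm}\label{measure}
Suppose that $g(U)=g\geq1$. There is a constant $C$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item For integers $a,N\geq1$ and $D\geq C\max(1,N/a)^{1/(g+1)}$, the sections of $\cO(aD,D)$ take all values on $U_N$.
\item Every irreducible $Y\subset\bP^m_k$ of dimension $y<g$ satisfies
\[\ord_\theta Y\leq C\,(\hgt Y+\deg Y)\,(\deg Y)^{\frac{y+1}{g-y}}.\]
\end{enumerate}
\end{thm}
\begin{proof}
Let $p$ be the closed point of $U$. We apply Theorem \ref{criterion} on $\bA^1\times\Omega$ with $L=\cO(a,1)$, $A=U_N$, $\rho=0$ and
\[\kappa=b\max(1,N/a)^{\frac1{g+1}},\]
where $b$ is given by Lemma \ref{bounded}. We check \eqref{hyp} for a variety $W$ of dimension $w$.

If $w\leq g$, each $Z_\alpha$ has rank less than $g$. It does not contain $U$, by Lemma \ref{smallmonodromy}, so each term of the sum is at most $b$. If $W\subset\{t=0\}$, each term is at most $1$. In both cases there are at most $\deg W$ terms, so \eqref{hyp} holds.

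In the remaining case $w\geq g+1$ and $t$ does not vanish on $W$. Each term is at most $N$, and the number of terms is at most
\[\mult_pW\leq\mult_p(W\cdot t)\leq(H_1\cdot H_2^{w-1}\cdot W)\leq a^{-1}\deg W.\]
The sum is at most $(N/a)\deg W\leq\kappa^w\deg W$, as required.

We conclude that $s(U_N)\leq C\max(1,N/a)^{1/(g+1)}$, with $C$ independent of $a$ and $N$. Lemma \ref{seshadri}(b) gives (a).

For (b), take $a=1+\lfloor\hgt Y/\deg Y\rfloor$. Then
\[(L^{y+1}\cdot\mathcal Y)=(y+1)a\deg Y+\hgt Y\leq(y+2)a\deg Y.\]
Suppose that $U_N\subset\mathcal Y$ and $N\geq a$. By Lemma \ref{CH},
\[N\leq s(U_N)^{y+1}(L^{y+1}\cdot\mathcal Y)\leq C\,(N/a)^{\frac{y+1}{g+1}}\,a\deg Y.\]
Hence $N\leq Ca(\deg Y)^{(g+1)/(g-y)}$, and this also holds when $N<a$. Since $a\deg Y\leq\hgt Y+\deg Y$, we obtain (b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{measureintro}]
Let $\cV$ be the Hodge realization of $M$ on $S$, with base point $\tau(0)$. By the theorem of Ayoub and Nori, in the form given in \cite[\S4.5]{BT}, the group $\bfG_\mot(M/\C)$ is the Zariski closure of the monodromy of $\cV$. So the two meanings of $g$ agree. The coordinates on $S$ and the matrix entries embed $\Omega$ in $\bA^m$, and $\theta$ is a lift of $\tau$ to $\Sigma$. The image of $\tau$ is Zariski dense in $S$ because $K\to k^\an$ is injective. Hence $g(U)=g$, and Theorem \ref{measure}(b) applies.
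\end{proof}

\begin{remark}
Over $k=\C(t_1,\dots,t_u)$ the graph of $\theta$ is a germ of dimension $u$. Theorem \ref{contact} then gives the measure $\ord_\theta Y\leq C(\deg\mathcal Y)^{(g+1)/(g-y)}$, where $\mathcal Y$ is the closure of $Y$ in $\bP^{u+m}$.
\end{remark}

\section{Applications}\label{secapp}

\subsection{Atypical intersections of finite length}
Let $\Omega\subset\bP^n$ as in the introduction.

\begin{cor}\label{finiteAS}
There is a constant $C$, depending only on $\cV$ and the embedding, with the following property. Let $W$ be a variety of dimension $1\leq w\leq g$ and degree $\delta$. Let $A\subset W\cap\Sigma$ be a finite scheme supported at one point, of length
\[\ell>C\,\delta^{\frac{g+1}{g+1-w}}.\]
Then there is a weakly special germ $Z$ of rank $h<g$ with
\[\len(A\cap Z)\geq C^{-1}(\ell/\delta)^{\frac{h+1}w}.\]
\end{cor}
\begin{proof}
Theorem \ref{uniform} gives a germ $Z$, of some rank $h$, with $D(A)\ll\len(A\cap Z)^{1/(h+1)}$. By \eqref{span} we have $\ell\leq\chi_W(D(A))\ll D(A)^w\delta$. Together these give the lower bound for $\len(A\cap Z)$. If $h=g$, that bound implies $\ell\gg(\ell/\delta)^{(g+1)/w}$, which contradicts the hypothesis when $C$ is large.
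\end{proof}

\subsection{Optimality of the exponents}

\begin{lemma}\label{bertini}
Let $A$ be a finite subscheme of the smooth locus of a variety $X\subset\bP$. Let $1\leq w<\dim X$ and $D\geq D(A)+2$. Then there is a variety $W\supset A$ of dimension $w$ whose class is $(DL)^{\dim X-w}\cdot X$.
\end{lemma}
\begin{proof}
By Lemma \ref{seshadri}(a) the ideal of $A$ is generated in degree $D-1$, so the forms of degree $D$ vanishing on $A$ embed $\bP\smallsetminus A$. Intersect $X$ with $\dim X-w$ general ones. By Bertini's theorem, the result is irreducible and generically reduced of dimension $w$ away from $A$. Along $A$ it is a complete intersection in a smooth variety, so it has no isolated or embedded points there. Its reduction therefore contains $A$.
\end{proof}

\begin{prop}\label{sharp}
\begin{enumerate}[label=(\alph*)]
\item Let $U$ be the whole formal germ of $\Sigma$ at $p$ and $u=\dim S\geq1$. Suppose that $\rho(U)=u/(u+g)$, which is automatic if $u=1$. Then the second exponent in Theorem \ref{contact} cannot be lowered, for any $c$.
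\item For all $u\geq1$ and $0\leq c<g$ there is an example in which the first exponent in Theorem \ref{contact} cannot be lowered.
\item In Theorem \ref{measureintro}, suppose that $K/k$ is finite and let $0\leq y<g$. For every $a\geq1$ and every large $D$ there is an irreducible $Y$ of dimension $y$ with
\[\deg Y\asymp D^{g-y},\qquad\hgt Y\asymp aD^{g-y},\qquad\ord_\theta Y\gg aD^{g+1}.\]
So the bound of that theorem is attained up to a constant.
\end{enumerate}
\end{prop}
\begin{proof}
(a) Apply Lemma \ref{bertini} to $U_N\subset\overline\Omega$. By Theorem \ref{main} we obtain a variety $W\supset U_N$ of dimension $u+c$ and degree $\ll N^{u(g-c)/(u+g)}$.

(b) Let $S_0=\bA^1\smallsetminus\{1,\dots,g\}$ carry the sum of the Kummer variations with periods $\log(x-i)$. Its monodromy has dimension $g$. Part (a) gives varieties $W_0$ of dimension $c+1$, degree $\ll N^{(g-c)/(g+1)}$, and order of contact at least $N$. Take $S=\bA^{u-1}\times S_0$, let $U$ be the germ of its leaf, and let $W$ be the closure of $\bA^{u-1}\times W_0$.

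(c) Here $S$ is a curve, on which $t$ is regular at $\tau(0)$. Let $X\subset\bP^1\times\bP^m$ be the closure of the graph of $t$ on $\Omega$. It has dimension $g+1$, it contains the graph $U$ of $\theta$ in its smooth locus, and $(H_1\cdot H_2^g\cdot X)>0$. Take $L=\cO(a,1)$. By Theorem \ref{measure}(a) there is $N\gg aD^{g+1}$ with $D(U_N)+2\leq D$. Lemma \ref{bertini} gives a variety $\mathcal Y\supset U_N$ of class $D^{g-y}(aH_1+H_2)^{g-y}\cdot X$. Its generic fiber $Y$ has the stated degree and height.
\end{proof}

\subsection{Exponentials}
Let $S=\mathbb G_m^g$ carry the sum of the Kummer variations of its coordinates. Then $\Omega\cong\bA^g\times\mathbb G_m^g$, and $\Sigma$ is the graph of the exponential map. For an irreducible germ $U$, the number $g(U)$ is the dimension of the smallest coset of a subtorus containing $\pi(U)$. Theorem \ref{measure} becomes the following refinement of Ax's theorem.

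\begin{cor}
Let $f_1,\dots,f_g\in t\C[[t]]$ be linearly independent over $\Q$, and put $\theta=(f_1,\dots,f_g,e^{f_1},\dots,e^{f_g})$. There is $\epsilon>0$ such that, for all integers $D'\geq D\geq1$, every power series is congruent modulo $t^{\lfloor\epsilon D'D^g\rfloor}$ to a polynomial in $t$ and $\theta$ of degree at most $D'$ in $t$ and total degree at most $D$ in $\theta$. Moreover, $\theta$ satisfies the inequality of Theorem \ref{measure}(b).
\end{cor}
\begin{proof}
For large $D$, use Theorem \ref{measure}(a) with $a=\lfloor D'/D\rfloor$. For bounded $D$, polynomials in $t$ alone suffice once $\epsilon$ is small. The last assertion is Theorem \ref{measure}(b).
\end{proof}

\subsection{Abelian surfaces}
The exponent in Theorem \ref{main} does depend on the point. Let $S$ be a fine moduli space of principally polarized abelian surfaces with level structure, and let $\cV$ be the first cohomology of the universal family. Then $\dim S=3$ and $\bfG=\mathbf{Sp}_4$, so $g=10$. Let $U$ be the whole formal germ of $\Sigma$ at $p$.

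Suppose that $\pi(p)$ is Hodge generic. By \cite[Theorem 1]{Andre}, the connected monodromy group of a positive-dimensional subvariety through $\pi(p)$ is normal in $\mathbf{Sp}_4$. It is nontrivial because the period map is not constant there, so it is $\mathbf{Sp}_4$. Hence
\[D(U_N)\asymp N^{3/13}.\]

Suppose instead that $\pi(p)$ is a product of two elliptic curves. A modular curve with monodromy $\mathbf{SL}_2$ passes through this point, so $\rho(U)\geq1/4$. The monodromy group of any curve in $S$ is semisimple and nontrivial, so it has dimension at least $3$. That of a surface has a symmetric domain of dimension at least $2$, so it has dimension at least $6$. Hence $\rho(U)=1/4$, and
\[D(U_N)\asymp N^{1/4}.\]

\end{document}
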